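\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsfonts}

\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\Area}{\mathrm{Area}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\CP}{\mathbb{CP}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}{Question}[section]
\numberwithin{equation}{section}

\begin{document}

\title[On the isoperimetric inequality for K\"ahler manifolds]{On the sharp isoperimetric inequality for K\"ahler manifolds with positive Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
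We determine the optimal Cheeger constant and the optimal isoperimetric constant for compact K\"ahler manifolds with $\Ric(\omega)\geq\omega$ in every dimension. In particular, a hypersurface has area at least half of the total volume if it bisects the volume, or if it is closed, embedded and minimal. Equality occurs only when the manifold splits off a round $\mathbb{CP}^1$. The proof combines two Bochner formulas for a Poisson equation, with weights depending on the gradient of the solution.
\end{abstract}

\maketitle

\section{Introduction}

A positive lower bound on the Ricci curvature prevents a closed manifold $(M^m,g)$ from having a narrow neck. To make this precise, write $P(A)$ for the perimeter of a set $A\subset M$, which is the area of $\partial A$ when the boundary is smooth. The normalized isoperimetric profile of $M$ is
\[
I_M(t)=\inf\left\{\frac{P(A)}{\Vol(M)}:\ \Vol(A)=t\,\Vol(M)\right\},\qquad t\in[0,1].
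\]
In Riemannian geometry, the smallest profile is that of the sphere.

\begin{theorem}[L\'evy, Gromov \cite{Gromov99}]\label{Thm: LG}
Let $(M^m,g)$ be a closed Riemannian manifold with $m\geq2$ and $\Ric(g)\geq g$, and let $\mathbb S^m$ be the round sphere of radius $\sqrt{m-1}$. Then $I_M\geq I_{\mathbb S^m}$.
\end{theorem}

The sphere $\mathbb S^{2n}$ is not K\"ahler when $n\geq2$, so one expects K\"ahler manifolds to satisfy stronger comparison theorems. Finding the optimal ones is a basic problem in K\"ahler geometry. The answers for the first eigenvalue and the volume are as follows. Throughout, manifolds are connected, $n$ is the complex dimension, and $\omega_{\CP^n}$ is the Fubini--Study metric with $\Ric(\omega_{\CP^n})=\omega_{\CP^n}$. In particular, $(\CP^1,\omega_{\CP^1})$ is the unit round sphere.

\begin{theorem}[Lichnerowicz \cite{Lich58}, Zhang \cite{Zhang22}]\label{Thm: LZ}
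Let $(M,\omega)$ be a compact $n$-dimensional K\"ahler manifold with $\Ric(\omega)\geq\omega$. Then the first positive eigenvalue of the Riemannian Laplacian satisfies $\lambda_1\geq2$, and
\[
\Vol(M,\omega)\leq\Vol(\CP^n,\omega_{\CP^n}).
\]
The volumes are equal if and only if $(M,\omega)$ is biholomorphically isometric to $(\CP^n,\omega_{\CP^n})$.
\end{theorem}

Rigidity and gap theorems for these estimates were proved by Chu--Wang--Zhang \cite{CWZ25} and Li--Miao--Zhang \cite{LMZ26}. For other quantities, $\CP^n$ need not be extremal. Liu--Yuan \cite{LY18} noted this for the diameter, where the sharp comparisons with $\CP^n$ in \cite{DS23,CLZ25,Zhu26} assume a bound on the bisectional or holomorphic sectional curvature. Under a Ricci lower bound, Liu \cite{Liu14}, Baudoin--Munteanu \cite{BM19} and Chakraborty--Wang--Wu \cite{CWW26} improved the Riemannian constants in several diameter and Sobolev type estimates. To our knowledge, no sharp lower bound for the perimeter was known in the K\"ahler category when $n\geq2$. We consider the two classical constants.

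\begin{definition}
Let $(M,\omega)$ be a compact $n$-dimensional K\"ahler manifold. Its Cheeger constant and its isoperimetric constant are
\[
h(M)=\inf_A\frac{P(A)}{\Vol(A)},\qquad C_I(M)=\inf_A\frac{P(A)^{2n}}{\Vol(A)^{2n-1}},
\]
where $A$ runs over all sets with $0<\Vol(A)\leq\frac12\Vol(M)$.
\end{definition}

When $\Ric(\omega)\geq\omega$, Theorem \ref{Thm: LG} gives
\begin{equation}\label{Eq: hn}
h(M)\geq h_n:=2I_{\mathbb S^{2n}}(1/2)=\frac{2\,\Gamma(n+\frac12)}{\Gamma(n)\sqrt{\pi(2n-1)}}.
\end{equation}
This sequence decreases from $h_1=1$ and $h_2=\sqrt3/2$ to $\sqrt{2/\pi}\approx0.798$. Inserting $\lambda_1\geq2$ into the Buser inequality of De Ponti--Mondino \cite{DPM21} raises the bound to about $0.908$.

\begin{question}\label{Question}
What are the optimal lower bounds for $h(M)$ and $C_I(M)/\Vol(M)$ among compact $n$-dimensional K\"ahler manifolds with $\Ric(\omega)\geq\omega$, and which manifolds attain them?
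\end{question}

Our main result answers Question \ref{Question} in every dimension. The bounds do not depend on $n$, and the extremal manifolds are products with $\CP^1$.

\begin{theorem}\label{Thm: main1}
Let $(M,\omega)$ be a compact $n$-dimensional K\"ahler manifold with $\Ric(\omega)\geq\omega$, and let $A\subset M$ be a set of finite perimeter with $0<\Vol(A)\leq\frac12\Vol(M)$. Then
\begin{equation}\label{Eq: main a}
P(A)\geq\frac{2\,\Vol(A)\,\Vol(M\setminus A)}{\Vol(M)}
\end{equation}
and
\begin{equation}\label{Eq: main b}
P(A)^{2n}\geq\frac12\Vol(M)\,\Vol(A)^{2n-1}.
\end{equation}
Equality holds in either one if and only if there is a biholomorphic isometry
\begin{equation}\label{Eq: splitting}
(M,\omega)\cong(\CP^1,\omega_{\CP^1})\times(N,\omega_N)
\end{equation}
under which $A$ is, up to a null set, the product of a hemisphere with $N$.
\end{theorem}

Here $N$ can be any compact $(n-1)$-dimensional K\"ahler manifold with $\Ric(\omega_N)\geq\omega_N$. Thus Theorem \ref{Thm: main1} also solves the isoperimetric problem at half volume in all of these products. For products of round spheres, the minimality of a hemisphere times the other factors is due to Barthe \cite{Barthe01}.

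\begin{corollary}\label{Cor: constants}
Let $(M,\omega)$ be as in Theorem \ref{Thm: main1}.
\begin{enumerate}\setlength{\itemsep}{1mm}
\item[(i)] We have $h(M)\geq1$ and $C_I(M)\geq\frac12\Vol(M)$. Equality holds in either one if and only if $M$ splits as in \eqref{Eq: splitting}.
\item[(ii)] Every smooth function $f$ with mean value $\bar f$ satisfies
\[
\int_M|f-\bar f|\leq\int_M|\nabla f|.
\]
The constant $1$ is optimal in every dimension.
\item[(iii)] Suppose $n\geq2$, and define $\gamma_n>1$ by $\gamma_nI_{\mathbb S^{2n}}\big(1/(2\gamma_n)\big)=1/2$. Then
\[
I_M(t)\geq\gamma_nI_{\mathbb S^{2n}}(t/\gamma_n)>I_{\mathbb S^{2n}}(t)\quad\mbox{for all }t\in(0,1/2].
\]
\end{enumerate}
\end{corollary}

Part (iii) improves the L\'evy--Gromov inequality at every volume. Our bounds for $I_M(t)$ are attained only at $t=1/2$, and we do not determine the optimal bound for other values of $t$. Appendix \ref{sec:app} shows that no single K\"ahler manifold can serve as the model for all $t$.

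\medskip

Our second result is a sharp area bound for minimal hypersurfaces. It requires no assumption on the enclosed volume.

\begin{theorem}\label{Thm: main2}
Let $(M,\omega)$ be a compact $n$-dimensional K\"ahler manifold with $\Ric(\omega)\geq\omega$, and let $\Sigma\subset M$ be a closed connected embedded minimal real hypersurface. Then
\[
\Area(\Sigma)\geq\frac12\Vol(M).
\]
Equality holds if and only if $M$ splits as in \eqref{Eq: splitting} and $\Sigma$ is the product of a great circle with $N$.
\end{theorem}

Both theorems rest on the following inequality, which we prove with an explicit remainder.

\begin{proposition}\label{Prop: variance}
Let $(M,\omega)$ be a compact K\"ahler manifold with $\Ric(\omega)\geq\omega$. Then every smooth function $f:M\to[-1,1]$ satisfies
\[
\int_M(f-\bar f)^2\leq\int_M|\nabla f|.
\]
\end{proposition}

The proof of Theorem \ref{Thm: LG} estimates the volume along each geodesic normal to an isoperimetric hypersurface. We instead solve $\Delta u=f-\bar f$ and integrate the Bochner formulas for the two types of the Hessian of $u$ against the weights
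\[
\frac1{1+|\nabla u|^2}\qquad\mbox{and}\qquad\frac{|\nabla u|^2}{3(1+|\nabla u|^2)}.
\]
The two formulas are classical, and they also underlie \cite{Lich58,Liu14,BM19}. Linear elliptic equations have been used for isoperimetric type inequalities by Ros \cite{Ros87}, Cabr\'e \cite{Cabre08} and Brendle \cite{Brendle23}. Weights involving the gradient appear in Colding's monotonicity formulas \cite{Colding12}. The new point is the choice of weights. They depend only on $|\nabla u|$, so they remain continuous where $f$ jumps. They are also tuned so that nothing is lost for a hemisphere in $\CP^1$.

\bigskip

For other recent sharp inequalities on K\"ahler manifolds with positive curvature, see \cite{DS26,FWY26,Tsiamis26}.

\bigskip

Section \ref{Sec: Bochner} contains the weighted Bochner formula, the proof of Proposition \ref{Prop: variance}, and its extension to sets of finite perimeter. Section \ref{Sec: main theorems} treats the case of equality and proves Theorem \ref{Thm: main1}, Corollary \ref{Cor: constants} and Theorem \ref{Thm: main2}. The results we quote are stated in Appendix \ref{sec:pre}.

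\section{A weighted Bochner formula}\label{Sec: Bochner}

In this section, $(M,\omega)$ is a compact K\"ahler manifold with Riemannian metric $g$ and complex structure $J$. We assume $\Ric(\omega)\geq\omega$, that is, $\Ric(g)\geq g$. All integrals, norms and operators are the Riemannian ones, and $\Delta=\dv\nabla$.

We identify symmetric $2$-tensors with symmetric endomorphisms of $TM$. Such an endomorphism $S$ has the orthogonal decomposition
\[
S=S^++S^-,\qquad S^\pm=\tfrac12(S\mp JSJ),
\]
where $S^+$ commutes with $J$ and $S^-$ anticommutes with $J$.

Fix a smooth function $f:M\to[-1,1]$. Let $u$ be the solution with mean zero of
\begin{equation}\label{Eq: Poisson}
\Delta u=\varphi:=f-\bar f,
\end{equation}
and set
\[
\xi=\nabla u,\qquad y=|\xi|^2,\qquad H=\nabla^2u.
\]
We begin with the two classical identities.

\begin{lemma}\label{Lem: Bochner}
We have
\begin{align}
\dv(2H^-\xi-\varphi\xi)&=2|H^-|^2-\varphi^2+2\Ric(\xi,\xi),\label{Eq: B-}\\
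\dv(2H^+\xi-\varphi\xi)&=2|H^+|^2-\varphi^2.\label{Eq: B+}
\end{align}
\end{lemma}

\begin{proof}
Every vector field $X$ satisfies
\[
\dv\big(\nabla_XX-(\dv X)X\big)=\Ric(X,X)+\tr(\nabla X\circ\nabla X)-(\dv X)^2.
\]
For $X=\xi$ this reads
\[
\dv(H^+\xi+H^-\xi-\varphi\xi)=\Ric(\xi,\xi)+|H^+|^2+|H^-|^2-\varphi^2.
\]
For $X=J\xi$ we have $\nabla X=JH$, $\dv X=\tr(JH)=0$ and $\Ric(X,X)=\Ric(\xi,\xi)$. Since $JHJ=H^--H^+$, we obtain
\[
\dv(H^-\xi-H^+\xi)=\Ric(\xi,\xi)+|H^-|^2-|H^+|^2.
\]
The sum and the difference of these two equations are \eqref{Eq: B-} and \eqref{Eq: B+}.
\end{proof}

The weights will produce the following quadratic form on symmetric endomorphisms:
\begin{equation}\label{Eq: Q}
\begin{split}
\mathcal Q(S)={}&6(1+y)|S^-|^2+2y(1+y)|S^+|^2\\
&-12|S^-\xi|^2+4|S^+\xi|^2-8\langle S^+\xi,S^-\xi\rangle.
\end{split}
\end{equation}
At a point where $\xi\neq0$, let $\Pi$ be the orthogonal projection onto the plane spanned by $\xi$ and $J\xi$, and put
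\[
K=\Pi+\xi\otimes\xi-J\xi\otimes J\xi.
\]

\begin{lemma}\label{Lem: Q}
For every symmetric endomorphism $S$ we have
\begin{equation}\label{Eq: Q positive}
\mathcal Q(S)\geq2|S^-|^2+2y|S^+|^2.
\end{equation}
If $\xi\neq0$, then for every $\lambda\in\mathbb R$,
\begin{equation}\label{Eq: square}
\mathcal Q(S)-16\lambda\langle S\xi,\xi\rangle=\mathcal Q(S-\lambda K)-8\lambda^2y(1+y).
\end{equation}
\end{lemma}

\begin{proof}
The vectors $\xi$ and $J\xi$ are orthogonal and of equal length, and $|S^\pm J\xi|=|S^\pm\xi|$. Hence
\[
|S^\pm\xi|^2\leq\frac y2|S^\pm|^2.
\]
It follows that $12|S^-\xi|^2\leq6y|S^-|^2$ and
\[
8|\langle S^+\xi,S^-\xi\rangle|\leq4y|S^+||S^-|\leq4|S^-|^2+y^2|S^+|^2.
\]
Substituting these into \eqref{Eq: Q} gives \eqref{Eq: Q positive}.

Next, $K^+=\Pi$ and $K^-=\xi\otimes\xi-J\xi\otimes J\xi$, so $K^+\xi=\xi$ and $K^-\xi=y\xi$. Write $a=\langle S^+\xi,\xi\rangle$ and $b=\langle S^-\xi,\xi\rangle$. Then
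\[
\langle S^+,K^+\rangle=\frac{2a}y,\qquad\langle S^-,K^-\rangle=2b.
\]
The symmetric bilinear form associated with $\mathcal Q$ therefore satisfies
\[
\begin{split}
\mathcal Q(S,K)&=12(1+y)b+4(1+y)a-12yb+4a-4(ya+b)\\
&=8(a+b)=8\langle S\xi,\xi\rangle.
\end{split}
\]
In particular $\mathcal Q(K)=8y(1+y)$. Expanding $\mathcal Q(S-\lambda K)$ gives \eqref{Eq: square}.
\end{proof}

We now introduce the smooth vector field
\begin{equation}\label{Eq: W}
W=\frac{2H^-\xi-\varphi\xi}{1+y}+\frac{y\,(2H^+\xi-\varphi\xi)}{3(1+y)}+\frac{2f\xi}{1+y}.
\end{equation}
Where $\xi\neq0$, we define
\[
E=H-\frac{2f+\bar f}4K
\]
and
\begin{equation}\label{Eq: R}
\mathcal R=\frac y{1+y}\left(2(1-f^2)+\frac{\bar f^{\,2}}2\right)+\frac{2\big(|E^-|^2+y|E^+|^2\big)}{3(1+y)^2}.
\end{equation}
Where $\xi=0$, we set $\mathcal R=0$. Since $|f|\leq1$, we have $\mathcal R\geq0$ everywhere.

\begin{lemma}\label{Lem: key}
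At every point of $M$,
\[
\dv W\geq2f\varphi-\varphi^2+\mathcal R+\frac{2\langle\nabla f,\xi\rangle}{1+y}.
\]
\end{lemma}

\begin{proof}
From $\nabla y=2H\xi$ we get
\[
\nabla\frac1{1+y}=-\frac{2H\xi}{(1+y)^2},\qquad\nabla\frac y{3(1+y)}=\frac{2H\xi}{3(1+y)^2}.
\]
Together with Lemma \ref{Lem: Bochner}, this gives
\[
\begin{split}
3(1+y)^2\dv W={}&3(1+y)\big(2|H^-|^2-\varphi^2+2\Ric(\xi,\xi)\big)\\
&+y(1+y)\big(2|H^+|^2-\varphi^2\big)\\
&-6\langle H\xi,2H^-\xi-\varphi\xi\rangle+2\langle H\xi,2H^+\xi-\varphi\xi\rangle\\
&+6(1+y)\big(f\varphi+\langle\nabla f,\xi\rangle\big)-12f\langle H\xi,\xi\rangle.
\end{split}
\]
The terms containing two factors of $H$ add up to $\mathcal Q(H)$. Using $\Ric(\xi,\xi)\geq y$, we arrive at
\begin{equation}\label{Eq: div W}
\begin{split}
3(1+y)^2\dv W\geq{}&\mathcal Q(H)-4(3f-\varphi)\langle H\xi,\xi\rangle\\
&+(1+y)\big(6f\varphi-(3+y)\varphi^2+6y+6\langle\nabla f,\xi\rangle\big).
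\end{split}
\end{equation}
If $\xi=0$, the lemma follows from \eqref{Eq: div W} and $\mathcal Q(H)\geq0$.

Suppose $\xi\neq0$. Apply Lemma \ref{Lem: Q} with $\lambda=(3f-\varphi)/4=(2f+\bar f)/4$. Then the first line on the right of \eqref{Eq: div W} is at least
\[
2|E^-|^2+2y|E^+|^2-\frac12(3f-\varphi)^2\,y(1+y).
\]
The lemma now follows on dividing by $3(1+y)^2$ and using the identity
\[
\begin{split}
&6f\varphi-(3+y)\varphi^2+6y-\frac y2(3f-\varphi)^2\\
&\qquad=3(1+y)(2f\varphi-\varphi^2)+3y\left(2(1-f^2)+\frac{(f-\varphi)^2}2\right),
\end{split}
\]
in which $f-\varphi=\bar f$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop: variance}]
We have $\int_M\dv W=0$ and $\int_Mf\varphi=\int_M\varphi^2$. Integrating Lemma \ref{Lem: key} gives
\begin{equation}\label{Eq: integral}
\int_M(f-\bar f)^2+\int_M\mathcal R\leq-\int_M\Big\langle\nabla f,\frac{2\xi}{1+y}\Big\rangle.
\end{equation}
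The proposition follows because $\mathcal R\geq0$ and $2|\xi|\leq1+y$.
\end{proof}

\begin{remark}
Let $M=\CP^1\times N$, and let $\theta$ be the distance to a pole of $\CP^1$. Take $f=1$ for $\theta<\pi/2$ and $f=-1$ for $\theta>\pi/2$. On the first half we have $u=-2\log\cos(\theta/2)+\mathrm{const}$, so $|\xi|=\tan(\theta/2)$ and $H=K/2$. Thus $\mathcal R=0$, and $|\xi|=1$ where $f$ jumps. This example dictates the coefficients in \eqref{Eq: W}.
\end{remark}

We next pass from smooth functions to sets. Let $A$ be a set of finite perimeter, and let $f=2\cdot\mathbf 1_A-1$. Its distributional gradient $Df$ is a vector measure with total mass $2P(A)$. The solution $u$ of \eqref{Eq: Poisson} belongs to $W^{2,p}$ for every $p<\infty$, and hence to $C^1$. So $\xi$ and $y$ are continuous, while $H$, $E$ and $\mathcal R$ are defined almost everywhere by the same formulas as before.

\begin{proposition}\label{Prop: sets}
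With this notation,
\begin{equation}\label{Eq: sets}
\frac{4\,\Vol(A)\,\Vol(M\setminus A)}{\Vol(M)}+\int_M\mathcal R\leq\int_M\frac{2|\xi|}{1+|\xi|^2}\,\mathrm d|Df|\leq2P(A).
\end{equation}
\end{proposition}

\begin{proof}
By Lemma \ref{Lem: BV}, there are smooth functions $f_j:M\to[-1,1]$ which converge to $f$ in $L^1$ and satisfy $\int_M|\nabla f_j|\to2P(A)$. We use the subscript $j$ for the objects associated with $f_j$.

Since the $f_j$ are uniformly bounded, they converge to $f$ in every $L^p$ with $p<\infty$. By the elliptic $L^p$ estimate, $u_j\to u$ in $W^{2,p}$, and so $\xi_j\to\xi$ uniformly. After passing to a subsequence, $f_j\to f$ and $H_j\to H$ almost everywhere. Then $\mathcal R_j\to\mathcal R$ almost everywhere on $\{\xi\neq0\}$. As $\mathcal R_j\geq0$ and $\mathcal R=0$ on $\{\xi=0\}$, Fatou's lemma yields
\[
\int_M\mathcal R\leq\liminf_{j\to\infty}\int_M\mathcal R_j.
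\]
The vector fields $\nabla f_j$ are bounded in $L^1$ and converge weakly to $Df$ as measures. Therefore
\[
\int_M\Big\langle\nabla f_j,\frac{2\xi_j}{1+y_j}\Big\rangle\to\int_M\Big\langle\mathrm dDf,\frac{2\xi}{1+y}\Big\rangle.
\]
Finally,
\[
\int_M(f_j-\bar f_j)^2\to\int_M(f-\bar f)^2=\frac{4\,\Vol(A)\,\Vol(M\setminus A)}{\Vol(M)}.
\]
Taking the limit in \eqref{Eq: integral} gives \eqref{Eq: sets}.
\end{proof}

\section{Proof of main theorems}\label{Sec: main theorems}

Proposition \ref{Prop: sets} contains the inequality \eqref{Eq: main a}. We first analyze its case of equality. The idea is to recover the height function of the $\CP^1$ factor from $|\nabla u|$.

\begin{lemma}\label{Lem: height}
Suppose that $0<\Vol(A)<\Vol(M)$ and that equality holds in \eqref{Eq: main a}. Then $\bar f=0$, and the open set $U=\{\xi\neq0\}$ has full measure. Moreover, the function
\[
w=f\cdot\frac{1-y}{1+y}
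\]
agrees almost everywhere with a smooth function, which satisfies
\begin{equation}\label{Eq: w}
\nabla w=-\frac{2\xi}{1+y},\qquad|\nabla w|^2+w^2=1,\qquad\nabla^2w=-w\,\Pi\ \mbox{ on }U.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{Eq: sets}, we have $\mathcal R=0$ almost everywhere, and $y=1$ almost everywhere with respect to $|Df|$.

The Hessian of a $W^{2,p}$ function vanishes almost everywhere on its critical set \cite[Lemma 7.7]{GT}. On the other hand, $\Delta u=f-\bar f\neq0$ almost everywhere, since $|f|=1>|\bar f|$. Hence $U$ has full measure. It now follows from \eqref{Eq: R} that $\bar f=0$ and $E=0$, that is,
\begin{equation}\label{Eq: Hessian}
H=\frac f2\big(\Pi+\xi\otimes\xi-J\xi\otimes J\xi\big)\quad\mbox{almost everywhere}.
\end{equation}
In particular,
\[
\nabla y=2H\xi=f(1+y)\xi.
\]
So the function $\psi=(1-y)/(1+y)$ is Lipschitz, with $\nabla\psi=-2f\xi/(1+y)$, and it vanishes almost everywhere with respect to $|Df|$. Since $w=f\psi$ and $f^2=1$, the product rule gives
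\[
Dw=\psi\,Df+f\nabla\psi=-\frac{2\xi}{1+y}
\]
in the sense of distributions. Thus $w\in W^{2,p}$ for all $p<\infty$, and
\[
|\nabla w|^2=\frac{4y}{(1+y)^2}=1-\psi^2=1-w^2.
\]
Differentiating once more and using \eqref{Eq: Hessian}, we find that almost everywhere
\[
\begin{split}
\nabla^2w&=-\frac{2H}{1+y}+\frac{2f\,\xi\otimes\xi}{1+y}\\
&=\frac f{1+y}\big(-\Pi+\xi\otimes\xi+J\xi\otimes J\xi\big)
=\frac{f(y-1)}{1+y}\,\Pi=-w\,\Pi.
\end{split}
\]
Taking the trace gives $\Delta w=-2w$, so $w$ is smooth. The identities \eqref{Eq: w} then hold pointwise by continuity.
\end{proof}

\begin{lemma}\label{Lem: splitting}
Under the assumptions of Lemma \ref{Lem: height}, $M$ splits as in \eqref{Eq: splitting}, and $A$ is the product of a hemisphere with $N$ up to a null set.
\end{lemma}

\begin{proof}
On $U$, the image $\mathcal D$ of $\Pi$ is spanned by the smooth vector fields $\nabla w$ and $J\nabla w$. For every tangent vector $X$, \eqref{Eq: w} gives
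\[
\nabla_X\nabla w=-w\,\Pi X\in\mathcal D,\qquad\nabla_X(J\nabla w)=-w\,J\Pi X\in\mathcal D.
\]
Hence $\Pi$ is parallel on $U$. On $M\setminus U$ we have $\nabla w=0$ and so $w^2=1$. The formula $\Pi=-\nabla^2w/w$ therefore extends $\Pi$ smoothly to all of $M$. Since $U$ is dense, the extension is a parallel orthogonal projection of rank two which commutes with $J$.

By Theorem \ref{Thm: Kobayashi}, $M$ is simply connected. The de Rham decomposition theorem shows that $M$ is a K\"ahler product $C\times N$, where $C$ is a compact complex curve tangent to $\mathcal D$. As $\nabla w\in\mathcal D$, the function $w$ is a nonconstant function on $C$, and $\nabla^2w=-w\,g_C$. By Theorem \ref{Thm: Obata}, $C$ is the unit round sphere and $w$ is a linear function on it. So each of $\{w>0\}$ and $\{w<0\}$ is the product of an open hemisphere with $N$.

On each of these two connected sets, $f$ agrees almost everywhere with the continuous function $\psi/w$. Since $f$ takes only the values $\pm1$, it is almost everywhere constant on each of them. The two constants are opposite because $\bar f=0$. Thus $A$ is one of the two sets, up to a null set.
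\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm: main1}]
If $M=\CP^1\times N$ and $A$ is the product of a hemisphere with $N$, then
\[
P(A)=2\pi\Vol(N)=\Vol(A)=\tfrac12\Vol(M).
\]
So equality holds in both \eqref{Eq: main a} and \eqref{Eq: main b}. Together with Proposition \ref{Prop: sets} and Lemma \ref{Lem: splitting}, this proves all the assertions about \eqref{Eq: main a}. In particular,
\begin{equation}\label{Eq: profile}
I_M(t)\geq2t(1-t),\qquad I_M(1/2)\geq1/2.
\end{equation}

Set $q=2n/(2n-1)$. By Theorem \ref{Thm: Bayle}, the function $I_M^q$ is concave and vanishes at $0$. Hence
\begin{equation}\label{Eq: concave}
I_M(t)\geq(2t)^{1/q}I_M(1/2)\geq\tfrac12(2t)^{1/q}\quad\mbox{for }t\in[0,1/2].
\end{equation}
Raising this to the power $2n$ gives \eqref{Eq: main b}.

Suppose that equality holds in \eqref{Eq: main b}, and let $t_0=\Vol(A)/\Vol(M)$. The function $I_M(t)^q-2^{1-q}t$ is concave and nonnegative on $[0,1/2]$, and it vanishes at $t_0$. If $t_0<1/2$, it vanishes identically, so $I_M(t)=\frac12(2t)^{1/q}$ on $[0,1/2]$. This function has a positive left derivative at $1/2$, which contradicts \eqref{Eq: profile} for $t$ slightly less than $1/2$. Therefore $t_0=1/2$. Then equality also holds in \eqref{Eq: main a}, and Lemma \ref{Lem: splitting} applies.
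\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor: constants}]
(i) Since $(2t)^{1/q}\geq2t$ on $[0,1/2]$, the first inequality in \eqref{Eq: concave} shows that
\[
h(M)=2I_M(1/2),\qquad C_I(M)=\tfrac12\Vol(M)\big(2I_M(1/2)\big)^{2n}.
\]
By Lemma \ref{Lem: BV}, the infimum defining $I_M(1/2)$ is attained. The claim follows from Theorem \ref{Thm: main1}.

\smallskip

(ii) Inequality \eqref{Eq: main a} is symmetric in $A$ and $M\setminus A$, so it holds for sets of any volume. It can be written as
\[
\int_M\Big|\mathbf 1_A-\frac{\Vol(A)}{\Vol(M)}\Big|\leq P(A).
\]
With $A_s=\{f>s\}$ we have
\[
f-\bar f=\int_{\mathbb R}\Big(\mathbf 1_{A_s}-\frac{\Vol(A_s)}{\Vol(M)}\Big)\,\mathrm ds.
\]
The triangle inequality and the coarea formula give (ii). To see that the constant is optimal, approximate $\mathbf 1_A$ as in Lemma \ref{Lem: BV}, where $A$ is the product of a hemisphere with $\CP^{n-1}$.

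\smallskip

(iii) The function $I_{\mathbb S^{2n}}(s)/s$ is strictly decreasing and tends to infinity as $s\to0$. Its value at $s=1/2$ is $h_n$, and $h_n<1$ for $n\geq2$ by \eqref{Eq: hn}. So $\gamma_n>1$ is well defined, and the strict inequality in (iii) holds.

Put $F=I_M^q$ and $G(t)=\big(\gamma_nI_{\mathbb S^{2n}}(t/\gamma_n)\big)^q$. Then $F(0)=G(0)=0$ and $F(1/2)\geq G(1/2)$. By scaling the equation for the sphere in Theorem \ref{Thm: Bayle}, we have $G''=-qG^{(1-n)/n}$. If $F-G$ had a negative minimum on $[0,1/2]$, it would be attained at an interior point $t_0$. There we would have
\[
\overline{D^2}F(t_0)\geq G''(t_0)=-qG(t_0)^{(1-n)/n}>-qF(t_0)^{(1-n)/n},
\]
contrary to Theorem \ref{Thm: Bayle}. Hence $F\geq G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm: main2}]
Since $M$ is simply connected, $\Sigma$ separates $M$ into two components. Let $\rho$ be the signed distance to $\Sigma$, and let $A_s=\{\rho<s\}$. We have $|\nabla\rho|=1$ almost everywhere. By the coarea formula and Theorem \ref{Thm: HK} with $m=2n$,
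\[
\int_a^bP(A_s)\,\mathrm ds=\Vol\{a<\rho<b\}\leq\Area(\Sigma)\int_a^b\mathcal J(s)\,\mathrm ds
\]
for all $a<b$. Thus $P(A_s)\leq\Area(\Sigma)\mathcal J(s)$ for almost every $s$. The map $s\mapsto\mathbf 1_{A_s}$ is continuous in $L^1$ and the perimeter is lower semicontinuous, so this bound holds for every $s$.

Choose $s_0$ with $\Vol(A_{s_0})=\frac12\Vol(M)$. Theorem \ref{Thm: main1} gives
\[
\tfrac12\Vol(M)\leq P(A_{s_0})\leq\Area(\Sigma)\mathcal J(s_0)\leq\Area(\Sigma).
\]
If $\Area(\Sigma)=\frac12\Vol(M)$, then $\mathcal J(s_0)=1$, so $s_0=0$ and $A_0$ attains equality in Theorem \ref{Thm: main1}. Hence $M=\CP^1\times N$, and $A_0$ is the product of a hemisphere with $N$ up to a null set. The support of the perimeter measure of $A_0$ is $\Sigma$, so $\Sigma$ is the product of a great circle with $N$. Conversely, such a product is totally geodesic and has area $\frac12\Vol(M)$.
\end{proof}

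\appendix

\section{Preliminary results}\label{sec:pre}

Here we state the known results used above.

\subsection{Sets of finite perimeter}

\begin{lemma}\label{Lem: BV}
Let $(M,g)$ be a closed Riemannian manifold.
\begin{enumerate}\setlength{\itemsep}{1mm}
\item[(i)] If $P(A)<\infty$, there are smooth functions $\chi_j:M\to[0,1]$ with $\chi_j\to\mathbf 1_A$ in $L^1$ and $\int_M|\nabla\chi_j|\to P(A)$.
\item[(ii)] The perimeter is lower semicontinuous under $L^1$ convergence. Every sequence of sets with bounded perimeters has a subsequence which converges in $L^1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), apply the heat semigroup to $\mathbf 1_A$ as in \cite{MPPP07}. Part (ii) follows from the Euclidean case \cite[Chapter 12]{Maggi12} and the definition of the perimeter by duality.
\end{proof}

\subsection{Ricci curvature}

For a continuous function $F$, write
\[
\overline{D^2}F(t)=\limsup_{s\to0}\frac{F(t+s)+F(t-s)-2F(t)}{s^2}.
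\]

\begin{theorem}[Bavard--Pansu \cite{BP86}, Bayle \cite{Bayle04}]\label{Thm: Bayle}
Let $(M^m,g)$ be a closed Riemannian manifold with $\Ric(g)\geq g$, and let $q=m/(m-1)$. Then $F=I_M^q$ is continuous and concave on $[0,1]$, vanishes exactly at the endpoints, and satisfies
\[
\overline{D^2}F\leq-qF^{(2-m)/m}\quad\mbox{on }(0,1).
\]
For $M=\mathbb S^m$, the function $F$ is smooth on $(0,1)$ and equality holds.
\end{theorem}

\begin{theorem}[Heintze--Karcher \cite{HK78}]\label{Thm: HK}
Let $(M^m,g)$ be a closed Riemannian manifold with $\Ric(g)\geq g$. Let $\Sigma$ be a closed embedded minimal hypersurface which separates $M$ into two components, and let $\rho$ be the signed distance to $\Sigma$. Then for all $a<b$,
\[
\Vol\{a<\rho<b\}\leq\Area(\Sigma)\int_a^b\mathcal J(s)\,\mathrm ds,
\]
where $\mathcal J(s)=\cos^{m-1}\big(s/\sqrt{m-1}\big)$ for $|s|\leq\frac\pi2\sqrt{m-1}$, and $\mathcal J(s)=0$ otherwise.
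\end{theorem}

\begin{theorem}[Kobayashi \cite{Kobayashi61}]\label{Thm: Kobayashi}
A compact K\"ahler manifold with positive Ricci curvature is simply connected.
\end{theorem}

\begin{theorem}[Obata \cite{Obata62}]\label{Thm: Obata}
Suppose that a closed Riemannian manifold of dimension at least two carries a nonconstant function $w$ with $\nabla^2w=-wg$. Then it is isometric to the unit sphere, and $w$ is the restriction of a linear function.
\end{theorem}

\section{Non-existence of a single model space}\label{sec:app}

In Theorem \ref{Thm: LG}, one manifold minimizes the profile at all volumes. We show that this fails in the K\"ahler category.

\begin{proposition}
Let $n\geq2$. Among compact $n$-dimensional K\"ahler manifolds with $\Ric(\omega)\geq\omega$, there is no $M_0$ such that $I_{M_0}\leq I_M$ for all $M$ in this class.
\end{proposition}

\begin{proof}
Suppose that $M_0$ exists. Comparison with $\CP^1\times\CP^{n-1}$ gives $I_{M_0}(1/2)\leq1/2$. By Corollary \ref{Cor: constants}, $M_0$ splits as $\CP^1\times N$, and so $b_2(M_0)\geq2$.

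On the other hand, B\'erard--Meyer \cite{BeM82} showed that every closed manifold $M$ of real dimension $2n$ satisfies
\[
\lim_{t\to0}\,t^{-\frac{2n-1}{2n}}I_M(t)=c_n\Vol(M)^{-\frac1{2n}},
\]
where $c_n$ is the Euclidean isoperimetric constant. Comparison with $\CP^n$ therefore gives $\Vol(M_0)\geq\Vol(\CP^n,\omega_{\CP^n})$. By Theorem \ref{Thm: LZ}, $M_0$ is $\CP^n$, which has $b_2=1$. This is a contradiction.
\end{proof}

\end{document}
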